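\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The limiting dynamics of stochastic gradient descent on singular zero sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a small learning rate limit theorem for stochastic gradient descent (SGD) along the zero set of a nonnegative real-analytic loss.
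The zero set need not be a manifold, and the Hessian may degenerate in any way.
The noise is assumed to satisfy the relatively finite variance condition of singular learning theory.
Over order $\eta^{-2}$ steps of size $\eta$, the iterates follow a solution of an explicit differential equation on the strata of a Thom stratification.
When the noise covariance is proportional to the Hessian, as for label noise and well-specified statistical models, this is the gradient flow of the trace of the Hessian.
In that case we also treat learning rates $k^{-\gamma}$ with $\gamma\le 1/2$.
Bounded trajectories that approach the zero set almost surely select critical points of the trace, converge to a single point if $\gamma=1/2$, and obey an analogue of Watanabe's free energy formula.
The local learning coefficient enters none of these laws, and SGD can pass straight through the most singular stratum.
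\end{abstract}

\section{Introduction and main results}

Let $z,z_1,z_2,\ldots$ be independent and identically distributed data, and let $\ell(x,z)$ be the loss of a parameter $x\in\R^d$, measured relative to an optimal parameter.
Consider stochastic gradient descent (SGD) with learning rates $\eta_k>0$,
\begin{equation}\label{eq:sgd}
x_{k+1}=x_k-\eta_k\nabla\ell(x_k,z_{k+1}).
\end{equation}
We write
\[
V(x)=\E\,\ell(x,z),\qquad Z=V^{-1}(0),\qquad H=\nabla^2V,\qquad \Sigma(x)=\E\big[\nabla\ell(x,z)\nabla\ell(x,z)^\top\big],
\]
and assume the following throughout.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $V$ is nonnegative and real-analytic, and $\emptyset\ne Z\ne\R^d$.
\item\label{A2} $\ell(\cdot,z)$ is $C^2$, and its $C^2$ norm on any ball has finite moments of all orders.
\item\label{A3} On any ball one has $\E[\ell(x,z)^2]\le C\,V(x)$ for some constant $C$.
\end{enumerate}
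Condition \ref{A3} is the \emph{relatively finite variance} hypothesis of singular learning theory \citep{Wat18}.
Some results use the additional condition
\begin{equation}\label{F}
\Sigma=\sigma^2H\ \text{ on $Z$, for a constant $\sigma>0$.}\tag{F}
\end{equation}
For a well-specified likelihood this is the information identity, with $\sigma=1$ and $H$ the Fisher information.
It also holds for least squares on a fixed dataset when fresh noise of variance $\sigma^2$ is added to the labels at each step.
We want to know how SGD moves once it has reached $Z$, without assuming anything about the geometry of $Z$ or the rank of $H$.

This question is raised by \citet{Lar26}, who studies the corresponding diffusion with isotropic noise.
He derives a candidate limit that is drawn toward the most singular parts of $Z$, as measured by the local learning coefficient (LLC).
He singles out noise with covariance $\nabla^2V$ as a case of particular interest that his methods do not cover, and asks how the dynamics relates to large-sample asymptotics.
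We address both points, working directly with the recursion \eqref{eq:sgd}.
Earlier work is discussed in Section~\ref{sec:slt}.

A heuristic look at an example shows what to expect.
For a real-analytic map $F$ and a standard Gaussian vector $z$, the loss
\begin{equation}\label{eq:gauss}
\ell(x,z)=\tfrac12|F(x)|^2-z\cdot F(x)
\end{equation}
satisfies \ref{A2}, \ref{A3} and \eqref{F}, with $V=\frac12|F|^2$ and $\sigma=1$.
Take $F(v,w)=v^{k_1}w^{k_2}$ on $\R^2$, so that $Z$ consists of the two axes, and start on the $v$-axis with a constant learning rate $\eta$.
If $k_2=1$, then $w$ is a fast variable with stationary variance about $\eta/2$.
Averaging $-\partial_vV$ gives $\dot v=-\frac12k_1v^{2k_1-1}$ in the time variable $t=k\eta^2$.
If $k_2\ge2$, the noise vanishes on the axis and nothing moves.
In both cases one finds the gradient flow of $\frac14\Delta V$ along the axis, whereas isotropic noise leads to Bessel processes.

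To state the general result we need strata and a drift.
A \emph{Thom stratification} of $Z$ is a locally finite partition into smooth subanalytic submanifolds such that, for every $x\in Z$,
\begin{equation}\label{eq:thom}
|P_x\nabla V(y)|=o(|\nabla V(y)|)\quad\text{as }y\to x.
\end{equation}
Here $P_x$ is the orthogonal projection onto the tangent space at $x$ of the stratum containing $x$.
Such stratifications always exist (Appendix~\ref{app:suban}), and we fix any one of them.
For $x\in Z$ define
\[
\Gamma(x)=\int_0^\infty e^{-rH(x)}\Sigma(x)e^{-rH(x)}dr,\qquad
b(x)=-\frac12\sum_{i,j}\Gamma_{ij}(x)\,\partial_i\partial_j\nabla V(x).
\]
We will see that $b$ is well-defined and locally bounded, although it may be discontinuous.
A \emph{solution} of
\begin{equation}\label{eq:ode}
\dot X_t=P_{X_t}b(X_t)
\end{equation}
is an absolutely continuous curve in $Z$ that satisfies the equation for almost every $t$.
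Solutions may pass from one stratum to another.
Under \eqref{F} the equation reduces to
\begin{equation}\label{eq:gf}
\dot X_t=-P_{X_t}\nabla R(X_t),\qquad R=\frac{\sigma^2}{4}\tr H.
\end{equation}
Let $\Phi_\tau$ denote the flow of $-\nabla V$.

\begin{theorem}\label{thm:main}
Let $\eta_k\equiv\eta$, and suppose that $\Phi_\tau(x_0)\to\bar x\in Z$ as $\tau\to\infty$.
Let $T>0$ be such that the solutions of \eqref{eq:ode} with $X_0=\bar x$, defined on intervals $[0,T']\subset[0,T]$, are uniformly bounded.
Then the set $\mathcal X$ of solutions on $[0,T]$ with $X_0=\bar x$ is nonempty, and for all $\varepsilon,L>0$,
\[
\P\Big(\inf_{X\in\mathcal X}\ \max_{0\le k\le T/\eta^2}\big|x_k-(\Phi_{k\eta}(x_0)-\bar x)-X_{k\eta^2}\big|>\varepsilon\Big)=O(\eta^L),\qquad\eta\to0.
\]
\end{theorem}

The condition on $T$ holds for small $T$, and for all $T$ if $Z$ is compact.
Under \eqref{F} it also holds for all $T$.
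Indeed, $R\ge0$ on $Z$ and
\begin{equation}\label{eq:dissipation}
R(X_t)=R(X_0)-\int_0^t|\dot X_r|^2dr,
\end{equation}
so that $|X_t-\bar x|^2\le tR(\bar x)$.

On an open dense subset of $Z$, the set $Z$ locally consists of a single stratum on which $H$ has constant rank.
There \eqref{eq:ode} has a $C^1$ right-hand side, and the limit is unique for as long as it stays in this subset.
The Hessian may still be degenerate in normal directions at every point of such a stratum, as in the neural network of Example~\ref{ex:tanh}.
At other points of $Z$ the limit can branch (Example~\ref{ex:branch}), which is why the theorem refers to a set of solutions.

Our second result concerns large samples.
Each step of \eqref{eq:sgd} uses a new observation, so $x_n$ is an estimator based on about $n$ observations and $V(x_n)$ is its generalization error.
Call $x\in Z$ \emph{critical} if $P_x\nabla R(x)=0$.

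\begin{theorem}\label{thm:large}
Assume \eqref{F}, and run \eqref{eq:sgd} for $k\ge k_0\ge1$ with $\eta_k=\eta_*k^{-\gamma}$, where $\eta_*>0$ and $0<\gamma\le1/2$.
Almost surely on the event $\Omega_0=\{\sup_k|x_k|<\infty,\ V(x_k)\to0\}$, the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $R(x_k)$ converges to a limit $R_\infty$, and every accumulation point of $(x_k)$ is critical.
\item If $\gamma=1/2$, then $x_k$ converges to a single critical point.
\item Both $\sum_{k<n}V(x_k)$ and $\sum_{k<n}\ell(x_k,z_{k+1})$ equal $(R_\infty+o(1))\sum_{k<n}\eta_k$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

When $Z$ is a manifold with nondegenerate normal Hessian, one proves results like Theorem~\ref{thm:main} by applying It\^o's formula to the limit map $\Phi_\infty$, following \citet{Kat91}.
That map need not be smooth in our setting.
We use instead the gradient flow for a short time $s$, followed by a proximal step of large length $U$.
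The flow damps the fast fluctuations, produces the drift $b$, and leaves a loss of some size $\nu$.
Nonnegativity of $V$ makes the proximal step smooth as long as $U\ll\nu^{-1/2}$.
The noise that survives this step supplies energy at rate $\eta U^{-2}$, which must be small compared with the rate $\eta^2$ at which the drift does work.
We therefore need
\[
\eta^{-1/2}\ll U\ll\nu^{-1/2}.
\]
A bootstrap based on the {\L}ojasiewicz inequality pushes $\nu$ below $\eta$ by a power, so this range is nonempty.
The outcome is an $L^2$ bound on the force that confines the iterates to $Z$, and \eqref{eq:thom} removes the tangential part of that force in the limit.

Section~\ref{sec:proj} constructs the approximate projection, and Section~\ref{sec:energy} proves the energy estimates.
The two theorems are proved in Sections~\ref{sec:limit} and~\ref{sec:large}, and Section~\ref{sec:examples} contains examples.
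The appendices supply a martingale inequality and the required subanalytic geometry.

\subsection{Singular learning theory and the implicit bias of SGD}\label{sec:slt}

The singularity type $(\lambda,m)$ of a point of $Z$ is defined by the order $\varepsilon^\lambda(\log 1/\varepsilon)^{m-1}$ of the local volume of $\{V\le\varepsilon\}$, and $\lambda$ is the LLC.
The free energy formula of \citet{Wat09,Wat18} says that the cumulative excess log loss of the Bayesian predictor grows like $\lambda\log n$, where $\lambda$ is the smallest LLC.
The posterior concentrates where this value is attained.
\citet{Lar26} proposes a dynamical counterpart for isotropic noise, and \citet{WZ26} show that annealed Langevin dynamics selects components of $Z$ by the same rule.

Theorem~\ref{thm:large} gives the corresponding statements for SGD driven by its own sampling noise, and they are different.
The trace of the Fisher information governs both the selected parameter and the cumulative loss.
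In Example~\ref{ex:through}, SGD crosses the unique most singular point at positive speed and heads for a point with the largest LLC.
So for this kind of noise there is no general attraction toward small LLC in the small learning rate limit.

The closest limit theorem is due to \citet{LWA22}.
They derive \eqref{eq:ode} and \eqref{eq:gf} when $Z$ is a manifold and the rank of $H$ equals its codimension; the regularizer $R$ was found by \citet{BGVV20}.
Extensions to other noise models and optimizers, such as \citet{SSP24} and \citet{ZWLL26}, keep this geometric framework.
Theorem~\ref{thm:main} removes both geometric hypotheses for analytic losses satisfying \ref{A3}.
\citet{DML21} need no manifold assumption.
They couple label noise SGD over short intervals to gradient descent on a penalized loss, and show that some iterate comes close to an approximate stationary point of that loss.
They do not identify a limiting evolution on $Z$.
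The idea of using a {\L}ojasiewicz inequality to keep a reference point at loss level $\eta^{1+\delta}$ appears in their work.

Proximal points as a tool for analyzing stochastic methods are used by \citet{DD19}.
Our way of passing to the limit on strata is modeled on \citet{BDLS07} and \citet{DDKL20}.
The final steps in the proofs of Theorem~\ref{thm:large}(i) and~(ii) follow \citet{BHS05} and \citet{AB09}, respectively.
The convergence theorems for analytic losses of \citet{Tad15} and \citet{DK21} concern square-summable learning rates, a regime that part~(ii) lies outside.
The constant in part~(iii) is classical at a nondegenerate isolated minimum.

Some limitations should be kept in mind.
\begin{itemize}
\item Condition \ref{A3} forces the noise to vanish on $Z$ in the directions of $\ker H$.
Injected isotropic noise is therefore not covered, and we make no claim about convergence to the candidate limit of \citet{Lar26}.
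\item When \eqref{eq:ode} has several solutions, we do not determine which are selected, or with what probabilities.
\item The critical points in Theorem~\ref{thm:large} need not be local minimizers of $R$ on $Z$.
For $\gamma<1/2$ we do not prove convergence to a single point.
\end{itemize}

\section{An approximate projection onto the zero set}\label{sec:proj}

Fix a closed ball $K$ that meets $Z$, and let $K_j$ be its closed $j$-neighborhood.
Constants $C,c>0$ may depend on the model and on $K$, but not on $\eta$, which is always assumed sufficiently small.
Write $\Theta=\nabla^3V$.
For a symmetric matrix $M$ we put $D^2F[M]=\sum_{i,j}M_{ij}\partial_i\partial_jF$ and $\Theta[M]=D^2(\nabla V)[M]$.

Since $V\ge0$, we have $|\nabla V|^2\le CV$ on $K_3$, so $\sqrt V$ is Lipschitz there.
The next lemma gives the higher-order versions of this fact, which are familiar from \citet{FP78}, and a similar bound on the noise.

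\begin{lemma}\label{lem:pos}
There is $C_0\ge1$ with the following property.
Let $x\in K_3$ and $\kappa\in(0,1]$ satisfy $\kappa\ge C_0\sqrt{V(x)}$, and put $A=H(x)+\kappa I$ and $|v|_A^2=v^\top Av$.
Then $H(x)\ge-\frac\kappa2I$, $\Sigma(x)\le CA$, and
\begin{equation}\label{eq:cubic}
|\Theta(x)[v_1,v_2,v_3]|\le C\big(|v_1|_A|v_2||v_3|+|v_1||v_2|_A|v_3|+|v_1||v_2||v_3|_A\big).
\end{equation}
Consequently, for every positive semidefinite $M$,
\begin{equation}\label{eq:cubicM}
|v\cdot\Theta(x)[M]|\le C\Big(|v|_A\tr M+|v|\sqrt{\tr M\,\tr(AM)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For $|v|=1$ and $|r|\le1$, nonnegativity and Taylor's formula give
\begin{equation}\label{eq:even}
0\le V(x+rv)\le V(x+rv)+V(x-rv)\le2V(x)+r^2v^\top H(x)v+Cr^4.
\end{equation}
Taking $r^4=V(x)$, or $r\to0$ if $V(x)=0$, yields $H(x)\ge-C\sqrt{V(x)}\,I$.
This is the first claim if $C_0$ is large.
Put $\omega=|v|_A$, so that $\kappa/2\le\omega^2\le C$ and $V(x)\le C\omega^4$.
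By \eqref{eq:even}, $0\le V(x+rv)\le C\omega^4$ for $|r|\le c\omega$.
With $r=c\omega$, conditions \ref{A2} and \ref{A3} give
\[
\|v\cdot\nabla\ell(x,z)\|_{L^2}\le r^{-1}\big(\|\ell(x+rv,z)\|_{L^2}+\|\ell(x,z)\|_{L^2}\big)+Cr\le C\omega,
\]
which is the second claim.
The cubic Taylor polynomial of $r\mapsto V(x+rv)$ is $O(\omega^4)$ on $[-c\omega,c\omega]$, so its top coefficient is $O(\omega)$.
Thus $|\Theta[v,v,v]|\le C|v|_A|v|^2$ for all $v$.
Polarization gives \eqref{eq:cubic} for unit vectors, and hence in general.
For \eqref{eq:cubicM}, diagonalize $M$ and use the Cauchy--Schwarz inequality.
\end{proof}

Letting $\kappa\to0$ at $x\in Z$ shows that $\Sigma(x)\le CH(x)$ and that $\Theta(x)$ vanishes on $(\ker H(x))^3$.
Hence $\Gamma$ and $b$ are locally bounded, and $H\Gamma+\Gamma H=\Sigma$ on $Z$.
Tangent spaces of strata lie in $\ker H$, because $\nabla V=0$ on $Z$.
Therefore
\begin{equation}\label{eq:kernel}
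P_x\Theta(x)[M]=0\quad\text{if $x\in Z$, $M$ is symmetric, and $H(x)M=0$.}
\end{equation}
Under \eqref{F}, the matrix $M=\frac{\sigma^2}2I-\Gamma(x)$ is of this kind, and \eqref{eq:gf} follows.

We now fix the scales.
By \ref{B1} and \ref{B2} of Appendix~\ref{app:suban} there are $\alpha\in(0,1/2]$ and $\nu_*\in(0,1/4]$ such that
\begin{equation}\label{eq:loj}
|\nabla V|^2\ge V^{2-\alpha}\quad\text{and}\quad\dist(\cdot,Z)\le V^\alpha\qquad\text{on }K_3\cap\{V\le4\nu_*\}.
\end{equation}
Set
\[
a=\frac\alpha{200}\le\frac1{400},\qquad s=\eta^{-8a},\qquad\nu_0=\eta^{1/2+40a},
\]
and let $\nu_1\in[\eta^{1+6a},2\eta^{1+6a})$ be such that $\nu_0/\nu_1$ is a power of two.
To each $\nu\in[\nu_1,\nu_0]$ we attach
\[
U=\eta^a\nu^{-1/2},\qquad A(y)=H(y)+U^{-1}I.
\]
Lemma~\ref{lem:pos} applies with $\kappa=1/U$ wherever $V\le4\nu$, and we have
\begin{equation}\label{eq:scales}
s^4\le\eta^{-1/4}\le U\le\eta^{-1/2-2a},\qquad s^3\nu_0\le U^{-1}.
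\end{equation}

For $u\ge0$, let $p_u(\xi)$ denote the minimizer of $y\mapsto uV(y)+\frac12|y-\xi|^2$ whenever it is unique.

\begin{lemma}\label{lem:prox}
Let $\nu\in[\nu_1,\nu_0]$, $0\le u\le U$ and $|f|\le\eta^{4/5}$, and let $\tilde x\in K_2$ satisfy $V(\tilde x)\le3\nu$.
Then $p$ is well-defined and smooth near $(u,\xi)$, where $\xi=\tilde x+uf$.
Put
\[
y=p_u(\xi),\qquad q=\nabla V(y)-f,\qquad A=A(y),\qquad J=(I+uH(y))^{-1}.
\]
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\tilde x-y=uq$, $V(y)\le4\nu$, $|\tilde x-y|\le C\sqrt{u\nu}$, and $\frac12A\le A(\tilde x)\le2A$.
\item $0<J\le2I$ and $AJ\le C(1+u)^{-1}I$.
At $\xi$ one has $Dp_u=J$, $D^2p_u=-uJ\Theta(y)[J\cdot,J\cdot]$, $|D^2p_u|\le CU^{1/2}$, and $|D^3p_u|\le CU^{3/2}$.
\item $J\nabla V(\tilde x)=q+Jf+O(\eta^a|q|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $U|f|^2=o(\nu)$.
Comparison with $\tilde x$ shows that any minimizer $y$ satisfies $uV(y)+\frac12|y-\xi|^2\le4u\nu$.
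It also satisfies
\begin{equation}\label{eq:EL}
y+u\nabla V(y)=\xi.
\end{equation}
This gives the first three claims in (a).
If $y+\delta$ is another minimizer, then $|\delta|^2\le CU\nu=C\eta^{2a}/U$.
Lemma~\ref{lem:pos} with $\kappa=1/(2U)$ and Young's inequality give
\[
\delta\cdot\big(\nabla V(y+\delta)-\nabla V(y)\big)\ge-\Big(\frac1{2U}+C|\delta|^2\Big)|\delta|^2,
\]
which is compatible with \eqref{eq:EL} only if $\delta=0$.

Every eigenvalue $h$ of $H(y)$ lies in $[-1/(2U),C]$.
Hence $1+uh\ge1/2$ and $h+1/U\le C(1+uh)/(1+u)$, which are the bounds on $J$.
Minimizers for nearby $(u,\xi)$ are close to $y$, so smoothness follows from \eqref{eq:EL} and the implicit function theorem.
Differentiating \eqref{eq:EL} gives the formulas in (b).
Since $|Jv|_A\le C(1+u)^{-1/2}|v|$, the bound on $D^2p_u$ follows from \eqref{eq:cubic}.
A third differentiation gives $|D^3p_u|\le Cu(1+|D^2p_u|)$.

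Now let $\delta=\tilde x-y=uq$.
By Taylor's formula and \eqref{eq:cubic},
\[
V(\tilde x)=V(y)+\nabla V(y)\cdot\delta+\tfrac12|\delta|_A^2-\tfrac1{2U}|\delta|^2+O\big(|\delta|_A|\delta|^2+|\delta|^4\big).
\]
Here $\nabla V(y)\cdot\delta=u|q|^2+uf\cdot q\ge-\nu$, while $|\delta|^2/U$ and $|\delta|^4$ are $O(\nu)$.
Therefore $|\delta|_A\le C\sqrt\nu$.
Since $|v|^2\le2U|v|_A^2$ for all $v$, we obtain
\[
|v^\top(H(\tilde x)-H(y))v|\le C\big(|\delta|_A|v|^2+|\delta||v||v|_A+|\delta|^2|v|^2\big)\le C\eta^a|v|_A^2,
\]
which completes (a).
Finally,
\[
\nabla V(\tilde x)=f+(I+uH(y))q+\tfrac12\Theta(y)[\delta,\delta]+O(|\delta|^3).
\]
After multiplication by $J$, the last two terms are bounded by
\[
C|\delta|\big(|\delta|_A+(1+u)^{-1/2}|\delta|+|\delta|^2\big)\le C\sqrt\nu\,u|q|\le C\eta^a|q|.\qedhere
\]
\end{proof}

For the gradient flow, rough estimates suffice.

\begin{lemma}\label{lem:flow}
Let $x\in K_1$ satisfy $V(x)\le3\nu_0$, and put $\rho=\sqrt{s\nu_0}$.
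For $0\le r\le s$ we have $|\Phi_r(x)-x|\le C\rho$ and $|D^j\Phi_r(x)|\le Cs^{j-1}$, $j=1,2,3$.
If $y\in K_3$ satisfies $V(y)\le4\nu_0$, and $\rho'=\rho+|y-x|$, then with $H$ and $\Theta$ evaluated at $y$,
\begin{align*}
D\Phi_r(x)&=e^{-rH}+O(s\rho'),\\
D^2\Phi_s(x)&=-\int_0^se^{-(s-r)H}\Theta[e^{-rH}\cdot,e^{-rH}\cdot]\,dr+O(s^2\rho').
\end{align*}
\end{lemma}

\begin{proof}
The energy identity gives $|\Phi_r(x)-x|^2\le rV(x)$.
Along the trajectory and at $y$, the Hessian is bounded below by $-C\sqrt{\nu_0}$, and $s\sqrt{\nu_0}\to0$.
So $e^{-rH}$ and the propagators of the variational equation on $[0,s]$ have norm at most $2$.
All the claims now follow from the variation of constants formula for the first three variational equations.
\end{proof}

Call $x\in K_1$ \emph{$\nu$-admissible} if $V(x)\le3\nu_0$ and $V(\Phi_s(x))\le3\nu$.
Near such points we define the approximate projection
\[
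\Pi_{u,f}(x)=p_u\big(\Phi_s(x)+uf\big).
\]
The vector $f$ plays the role of a constant external force.
We also define an approximate drift,
\begin{equation}\label{eq:beta}
b_\eta(x)=-\tfrac12\Theta(x)[\Gamma_s(x)],\qquad\Gamma_s(x)=\int_0^se^{-rH(x)}\Sigma(x)e^{-rH(x)}dr.
\end{equation}

\begin{proposition}\label{prop:Pi}
Let $\nu,u,f$ be as in Lemma~\ref{lem:prox} and let $x$ be $\nu$-admissible.
Let $y,q,A,J$ be given by that lemma with $\tilde x=\Phi_s(x)$.
Write $\Pi=\Pi_{u,f}$ and $g=\nabla\ell(x,z)$.
With derivatives evaluated at $x$, the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $|y-x|\le\eta^{1/8}$, $|D\Pi|\le C$, $|D^2\Pi|\le CU^{1/2}$, and $|D^3\Pi|\le CU^{3/2}$.
\item $D\Pi\,\nabla V(x)=q+Jf+O(\eta^a|q|)$.
\item $\E|D\Pi\,g|^2\le C/s$, $\E|D\Pi\,g|_A^2\le C(s+u)^{-2}$, and $|D\Pi\,g|_A^2\le C|g|^2/(1+u)$.
\item $|D^2\Pi[\Sigma(x)]|\le Cs$. If $\nu=\nu_1$ and $u=U$, then
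\[
\tfrac12D^2\Pi[\Sigma(x)]=Jb_\eta(x)+O(\eta^{4a}).
\]
\item $|b_\eta(x)|\le C$. If $\eta\to0$ and admissible points $x$ converge to $x_*\in Z$, then $P_{x_*}b_\eta(x)\to P_{x_*}b(x_*)$.
\end{enumerate}
Under \eqref{F}, parts \textnormal{(d)} and \textnormal{(e)} remain true with $-\nabla R$ in place of $b_\eta$.
\end{proposition}

\begin{proof}
(a): We have $|y-x|\le C(\rho+\sqrt{U\nu})\le C(\rho+\nu_0^{1/4})$.
The rest follows from the chain rule and \eqref{eq:scales}.

(b): Combine $D\Phi_s(x)\nabla V(x)=\nabla V(\tilde x)$ with Lemma~\ref{lem:prox}(c).

(c): Let $\tilde\Sigma=D\Phi_s\,\Sigma(x)\,D\Phi_s^\top$.
By \ref{A2} and Lemma~\ref{lem:flow} at the point $\tilde x$, the vector $D\Phi_s\,g$ differs from $e^{-sH(\tilde x)}\nabla\ell(\tilde x,z)$ by $O(s\rho)$ in $L^2$.
Lemma~\ref{lem:pos} and \eqref{eq:scales} then give
\[
\tilde\Sigma\le CA(\tilde x)e^{-2sH(\tilde x)}+CU^{-1}I.
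\]
Since $A(\tilde x)$ and $A$ are comparable, it follows that
\begin{equation}\label{eq:Sigmatilde}
\tilde\Sigma\le CA,\qquad\tr\tilde\Sigma\le C/s,\qquad\tr(A\tilde\Sigma)\le C/s^2.
\end{equation}
Now $D\Pi=JD\Phi_s$, and $J$ commutes with $A$.
Thus $\E|D\Pi\,g|^2\le4\tr\tilde\Sigma$.
Moreover $\E|D\Pi\,g|_A^2=\tr(JAJ\tilde\Sigma)$ is bounded both by $4\tr(A\tilde\Sigma)$ and by $C\tr(A^2J^2)\le C(1+u)^{-2}$.
The last bound in (c) follows from Lemma~\ref{lem:prox}(b).

(d): In this step $H$ and $\Theta$ are evaluated at $y$. We have
\[
D^2\Pi[\Sigma(x)]=JD^2\Phi_s[\Sigma(x)]-J\Theta[M],\qquad M=uJ\tilde\Sigma J\le CJ,
\]
by \eqref{eq:Sigmatilde}. This gives the first claim.
If $u=U$, then $\tr(AM)\le C/U$, so $|J\Theta[M]|\le CU^{-1/2}$ by \eqref{eq:cubicM}.
Inspecting eigenvalues shows that $|J(e^{-rH}-I)|\le Cs/U$ for $r\le s$.
Lemma~\ref{lem:flow} therefore gives
\[
\tfrac12JD^2\Phi_s[\Sigma(x)]=Jb_\eta(y)+O(s^2/U+s^2\eta^{1/8}).
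\]
Also $b_\eta(y)=b_\eta(x)+O(s^2\eta^{1/8})$.
All these errors are $O(\eta^{4a})$.

Under \eqref{F}, we have $\Sigma(y)=\sigma^2H+O(\nu_1^\alpha)$ by \eqref{eq:loj}, so that $\Gamma_s(y)=\frac{\sigma^2}2(I-e^{-2sH})+O(s\nu_1^\alpha)$.
Furthermore $\frac{\sigma^2}4\Theta[I]=\nabla R(y)$, and $|J\Theta[e^{-2sH}]|\le Cs^{-1/2}$ by \eqref{eq:cubicM}.
Hence $Jb_\eta(y)=-J\nabla R(x)+O(\eta^{4a})$.

(e): Lemma~\ref{lem:pos} at $x$ with $\kappa=C_0\sqrt{3\nu_0}$ shows that $|\Gamma_s(x)|\le C$ and that, at $x$,
\[
H\Gamma_s+\Gamma_sH=\Sigma-e^{-sH}\Sigma e^{-sH}=\Sigma+O(1/s).
\]
Any limit point of $\Gamma_s(x)$ is thus of the form $\Gamma(x_*)+M$ with $H(x_*)M+MH(x_*)=0$.
Since $H(x_*)\ge0$, this forces $H(x_*)M=0$, and \eqref{eq:kernel} gives the claim.
For $-\nabla R$ the claim follows from continuity and the identity $P_{x_*}b(x_*)=-P_{x_*}\nabla R(x_*)$.
\end{proof}

From now on $b_\eta$ means $-\nabla R$ whenever \eqref{F} is assumed.

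\section{Energy estimates}\label{sec:energy}

In this section all indices belong to a deterministic \emph{window} of at most $\eta^{-N_0}$ consecutive integers, on which $c_0\eta\le\eta_k\le\eta$.
Constants may depend on $c_0$, $N_0$, and a fixed $T\ge1$.
We use the two clocks
\[
\tau_k=\sum_{j<k}\eta_j,\qquad t_k=\sum_{j<k}\eta_j^2.
\]
A \emph{run} is an interval $[m,n]$ of indices on which $x_k\in K$, and its \emph{duration} is $t_n-t_m$.
A statement holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\eta^L)$ for every $L$.
All such bounds below are uniform in the indices involved, so polynomially many statements may be imposed at once.
Write $g_k=\nabla\ell(x_k,z_{k+1})$, and let $\E_k$ be conditional expectation given the $\sigma$-field $\mathcal F_k$ generated by the data up to $z_k$.

By \ref{A2}, w.o.p.\ $|g_k|\le\eta^{-a/2}$ whenever $x_k\in K$.
Apply Lemma~\ref{lem:mart} to the increments $\eta_k(g_k-\nabla V(x_k))$ and to their inner products with $\nabla V(x_k)$, setting them to zero when $x_k\notin K$.
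With Taylor's formula and Young's inequality we find that w.o.p., for every run $[i,j]$,
\begin{gather}
V(x_j)\le V(x_i)-\frac12\sum_{k=i}^{j-1}\eta_k|\nabla V(x_k)|^2+C\eta^{1-a}(1+\tau_j-\tau_i),\label{eq:crudeE}\\
\Big|x_j-x_i+\sum_{k=i}^{j-1}\eta_k\nabla V(x_k)\Big|^2\le C\eta^{1-a}(1+\tau_j-\tau_i).\label{eq:crudeX}
\end{gather}
These estimates are too weak on the time scale $\tau\approx1/\eta$.
The projected iterates satisfy much better ones.

\begin{lemma}\label{lem:energy}
Fix $\nu\in[\nu_1,\nu_0]$ and $m\le n$, and consider either of the following cases:
\begin{enumerate}[label=\textnormal{(\Roman*)}]
\item $f=0$ and $u_k=\min\{U,(\tau_n-\tau_k)/30\}$;
\item $f$ is $\mathcal F_m$-measurable with $|f|\le\eta^{4/5}$, and $u_k=U$.
\end{enumerate}
Put $\Pi_k=\Pi_{u_{k+1},f}$, $y_k=\Pi_{u_k,f}(x_k)$, and $y_k'=\Pi_k(x_k)$.
Let $q_k,A_k,J_k$ be the quantities attached to $y_k'$ in Lemma~\ref{lem:prox}, and define
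\[
w_k=\tfrac12\eta_kD^2\Pi_k(x_k)[\Sigma(x_k)]-J_kf,\qquad W(y)=V(y)-f\cdot y.
\]
Then the following holds w.o.p. If
\begin{equation}\label{eq:hyp}
x_k\in K,\qquad V(x_k)\le2\nu_0,\qquad V(\Phi_s(x_k))\le2\nu
\end{equation}
for $m\le k<n$, then for these $k$,
\begin{equation}\label{eq:uchange}
0\le V(y_k')-V(y_k)\le\tfrac1{10}\eta_k|q_k|^2,\qquad|y_k'-y_k|\le\eta_k|q_k|.
\end{equation}
Moreover, for every $i\in[m,n]$, with sums over $i\le k<n$,
\begin{equation}\label{eq:E}
W(y_n)\le W(y_i)-\tfrac12\sum\eta_k|q_k|^2+C\sum\eta_k\big(|w_k|^2+\eta U^{-2}\big)+C\eta^{1+7a},
\end{equation}
and, provided $t_n-t_i\le T$,
\begin{equation}\label{eq:X}
y_n-y_i=\sum(y_k'-y_k)+\sum\eta_k\big(w_k-q_k+O(\eta^a|q_k|)\big)+O(\eta^a).
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1.}
In case (II) we have $y_k'=y_k$.
In case (I), \eqref{eq:EL} gives $\partial_up_u=-J\nabla V(p_u)$.
Since $0\le u_k-u_{k+1}\le\eta_k/30$, the quantity $|\nabla V(p_u)|$ changes by a factor $1+O(\eta)$ as $u$ ranges over $[u_{k+1},u_k]$.
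Now \eqref{eq:uchange} follows from $0<J\le2I$.

\textit{Step 2.}
We have $|x_{k+1}-x_k|\le\eta^{1-a/2}=o(\sqrt{\nu_1})$.
Because $\sqrt V$ is Lipschitz and $|D\Phi_s|\le C$, condition \eqref{eq:hyp} makes the whole segment from $x_k$ to $x_{k+1}$ $\nu$-admissible.
Let $\Delta_k=y_{k+1}-y_k'=\Pi_k(x_{k+1})-\Pi_k(x_k)$.
Proposition~\ref{prop:Pi}(a),(b) and the bound $\eta^{3-3a/2}U^{3/2}\le\eta^{11/5}$ give
\begin{equation}\label{eq:step}
\Delta_k=\eta_k\big(w_k-q_k+O(\eta^a|q_k|)\big)+\zeta_k+O(\eta^{11/5}),
\end{equation}
where
\[
\zeta_k=-\eta_kD\Pi_k\big(g_k-\nabla V(x_k)\big)+\tfrac12\eta_k^2D^2\Pi_k\big[g_kg_k^\top-\Sigma(x_k)\big].
\]
We set this and the other martingale increments below to zero when \eqref{eq:hyp} fails at $k$.
Then $\E_k\zeta_k=0$ and $\E_k|\zeta_k|^r\le C_r\eta^r$ for all $r\ge2$, and Proposition~\ref{prop:Pi}(c) gives $\E_k|\zeta_k|^2\le C\eta^2/s$.
If $t_n-t_i\le T$, Lemma~\ref{lem:mart} yields $|\sum\zeta_k|\le C\eta^{3a}$, and \eqref{eq:X} follows.

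\textit{Step 3.}
By \eqref{eq:cubic} at $y_k'$,
\begin{align*}
W(y_{k+1})-W(y_k')&\le q_k\cdot\Delta_k+C|\Delta_k|_{A_k}^2+C|\Delta_k|^4\\
&\le q_k\cdot\Delta_k+C\eta_k^2|D\Pi_kg_k|_{A_k}^2+C\eta^{4-2a}U.
\end{align*}
Insert \eqref{eq:step}, use Young's inequality and \eqref{eq:uchange}, and note that $\eta U^{-2}\ge\eta^{2+4a}$.
The result is
\begin{multline}\label{eq:onestep}
W(y_{k+1})-W(y_k)\le-\tfrac7{10}\eta_k|q_k|^2+C\eta_k\big(|w_k|^2+\eta U^{-2}\big)\\
+q_k\cdot\zeta_k+C\eta_k^2|D\Pi_kg_k|_{A_k}^2.
\end{multline}
Since $|q_k|\le C\sqrt\nu+|f|\le\eta^{1/4}$, Lemma~\ref{lem:mart} gives
\[
\sum q_k\cdot\zeta_k\le C\eta^{-a/2}\Big(\eta^{5/4}+\Big(\frac\eta s\sum\eta_k|q_k|^2\Big)^{1/2}\Big)\le\tfrac1{10}\sum\eta_k|q_k|^2+C\eta^{1+7a}.
\]
For the last term of \eqref{eq:onestep} we use Proposition~\ref{prop:Pi}(c).
Its conditional means sum to at most
\[
C\eta\sum\eta_k(s+u_{k+1})^{-2}\le C\eta\big(s^{-1}+(\tau_n-\tau_i)U^{-2}\big).
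\]
Its conditional variances sum to at most $C\eta^3\sum\eta_k(1+u_{k+1})^{-2}$.
By Lemma~\ref{lem:mart}, the centered sum is therefore at most $C\eta^{3/2-a/2}(1+(\tau_n-\tau_i)U^{-2})$.
Summing \eqref{eq:onestep} now gives \eqref{eq:E}.
\end{proof}

Call $x_k$ \emph{relaxed} if \eqref{eq:hyp} holds with $\nu=\nu_1$, and call a run relaxed if all its points are.
The next result says that relaxation takes a negligible amount of time on the clock $t_k$, involves little displacement, and persists.

\begin{proposition}\label{prop:relax}
W.o.p., every run $[m,n]$ with $V(x_m)\le\nu_*$ contains an index $m'$ such that
\[
\tau_{m'}-\tau_m\le\eta^{a-1},\qquad\max_{m\le k\le m'}|x_k-x_m|\le CV(x_m)^{\alpha/2}+\eta^{a/2},
\]
and either $m'=n$ or $[m',n]$ is relaxed.
\end{proposition}

\begin{proof}
We consider levels $\nu\in2^{\mathbb Z}\nu_0$ and prove two claims for indices $i\le j$ in the run.
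\begin{enumerate}
\item If $\nu\in[\nu_0,2\nu_*]$ and $V(x_i)\le\nu$, then $V(x_j)\le2\nu$.
If in addition $\tau_j-\tau_i\ge40\nu^{\alpha-1}$, then $V(x_j)\le\nu/2$.
\item If $\nu\in[\nu_1,\nu_0]$ and $V(x_k)\le2\nu_0$ for all $k\in[i,n]$, the same is true with $V\circ\Phi_s$ in place of $V$.
\end{enumerate}
By induction on $j$ we may assume that the bound $2\nu$ holds on $[i,j)$.
For the first claim put $E_k=V(x_k)$ and $q_k=\nabla V(x_k)$, and use \eqref{eq:crudeE}, noting that $\nu_0^{2-\alpha}\ge\eta^{1-20a}$.
For the second claim, apply case (I) of Lemma~\ref{lem:energy} on $[i,j]$ and put $E_k=V(y_k)$.
Then $E_i\le V(\Phi_s(x_i))$, and $E_j=V(\Phi_s(x_j))$ because $u_j=0$.
Here $|w_k|\le C\eta s$, and
\[
\eta^2s^2+\eta U^{-2}=\eta^{2-16a}+\eta^{1-2a}\nu=o(\nu^{2-\alpha}),
\]
since $\nu^{2-\alpha}\ge\eta^{2-188a}$ and $\nu^{1-\alpha}\ge\eta^{1-194a}$.
In both cases $E_i\le\nu$ and, uniformly in $\nu$,
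\begin{equation}\label{eq:descent}
E_j\le E_l-\frac12\sum_{k=l}^{j-1}\eta_k|q_k|^2+o(\nu^{2-\alpha})(\tau_j-\tau_l)+o(\nu),\qquad i\le l\le j.
\end{equation}
Moreover $|q_k|^2\ge E_k^{2-\alpha}$, by \eqref{eq:loj} and \eqref{eq:uchange}.
If $E_l\le\nu/4$ for some $l\in[i,j]$, then \eqref{eq:descent} with the last such $l$ gives $E_j\le\nu/4+o(\nu)$.
Otherwise, $l=i$ gives $E_j\le\nu-\frac1{40}\nu^{2-\alpha}(\tau_j-\tau_i)+o(\nu)$.
Both claims follow.

While $\tau_j-\tau_i\le41\nu^{\alpha-1}$, inequality \eqref{eq:descent} also gives $\sum\eta_k|q_k|^2\le C\nu$, and hence $\sum\eta_k|q_k|\le C\nu^{\alpha/2}$.
During this time $\eta(\tau_j-\tau_i)\le C\eta^{194a}$.
Using \eqref{eq:crudeX} in the first case, and \eqref{eq:uchange}, \eqref{eq:X} and Proposition~\ref{prop:Pi}(a) in the second, we get
\begin{equation}\label{eq:stage}
|x_j-x_i|\le C\nu^{\alpha/2}+C\eta^a.
\end{equation}

Start at the smallest level $\nu\ge\max\{V(x_m),\nu_0\}$.
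Use the first claim to halve the level until $V(x_k)\le\nu_0$; afterwards $V(x_k)\le2\nu_0$ for the rest of the run.
Then use the second claim to halve the level until $V(\Phi_s(x_k))\le\nu_1$; afterwards the run is relaxed.
Let $m'$ be the index at which this procedure ends, or $n$ if the run ends first.
There are $O(\log1/\eta)$ stages, and $\tau_{m'}-\tau_m\le C\nu_1^{\alpha-1}\le\eta^{a-1}$.
Summing \eqref{eq:stage} over the stages bounds the displacement.
\end{proof}

From now on $\nu=\nu_1$.
For relaxed $x_k$ define
\begin{equation}\label{eq:v}
b_k=b_\eta(x_k),\qquad\hat y_k=\Pi_{U,\eta_kb_k}(x_k),\qquad v_k=b_k-\frac{\nabla V(\hat y_k)}{\eta_k}.
\end{equation}
Then $|\hat y_k-x_k|\le\eta^{1/8}$ and $V(\hat y_k)\le\eta$.
The vector $v_k$ is the effective velocity of SGD.
It is the sum of the drift and a confining force that is exactly a multiple of $\nabla V$ at a nearby point.

\begin{proposition}\label{prop:slow}
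W.o.p., every relaxed run $[m,n]$ of duration at most $T$ has the following properties, with sums over $m\le k<n$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $x_n-x_m=\sum\eta_k^2v_k+O(\eta^a)$ and $\sum\eta_k^2|v_k|^2\le C$.
\item If \eqref{F} holds and $|\eta_{k+1}-\eta_k|\le C\eta^3$ on the window, then
\[
R(x_n)\le R(x_m)-c\sum\eta_k^2|v_k|^2+C\eta^a.
\]
\item $\sum\eta_kV(x_k)=\frac14\sum\eta_k^2\tr\Sigma(x_k)+O(\eta^a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider case (II) of Lemma~\ref{lem:energy} with $f=O(\eta)$.
Proposition~\ref{prop:Pi}(d) gives
\begin{equation}\label{eq:w}
w_k=J_k(\eta_kb_k-f)+O(\eta^{1+4a}).
\end{equation}
By Lemma~\ref{lem:prox}(a), $\hat y_k-y_k=U(q_k+\eta_kv_k)$.
By Lemma~\ref{lem:prox}(b) and Taylor's formula, the same difference equals $UJ_k(\eta_kb_k-f)+O(U^{5/2}\eta^2)$.
Therefore
\begin{equation}\label{eq:vq}
\eta_kv_k=w_k-q_k+O(\eta^{1+4a}).
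\end{equation}
Note also that $0\le V(y_k)\le8\eta^{1+6a}$ and $\eta U^{-2}\le2\eta^{2+4a}$.

(a): Take $f=0$. Then $|w_k|\le C\eta$, and \eqref{eq:E} gives $\sum\eta_k|q_k|^2\le C\eta$, that is, $\sum|q_k|^2\le C$.
Both claims now follow from \eqref{eq:vq}, \eqref{eq:X}, and the Cauchy--Schwarz inequality.

(b): Split the run into $O(\eta^{-a})$ subruns $[i,j]$ of duration at most $\eta^a$.
On such a subrun $|\eta_k-\eta_i|\le C\eta^{1+a}$, and $|x_k-x_i|\le C\eta^{a/2}$ by (a).
Take $f=-\eta_i\nabla R(x_i)$.
Then \eqref{eq:w} gives $|w_k|\le C\eta^{1+a/2}$, so $|q_k|^2\ge\frac12\eta_k^2|v_k|^2-C\eta^{2+a}$ by \eqref{eq:vq}.
Write $D=\sum_{k=i}^{j-1}\eta_k^2|v_k|^2$.
Applying \eqref{eq:E} on $[i,j]$ and dividing by $\eta_i$, we obtain
\[
\nabla R(x_i)\cdot(x_j-x_i)\le-cD+C\eta^{2a}.
\]
By (a), $|x_j-x_i|^2\le2\eta^aD+C\eta^{2a}$.
Hence $R(x_j)-R(x_i)\le-\frac c2D+C\eta^{2a}$, and we sum over the subruns.

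(c): Let $\Psi(x)=\int_0^sV(\Phi_r(x))\,dr$, so that $\nabla\Psi\cdot\nabla V=V-V\circ\Phi_s$.
On $K_1\cap\{V\le3\nu_0\}$, Lemma~\ref{lem:flow} gives $0\le\Psi\le3s\nu_0$, $|\nabla\Psi|\le Cs\sqrt{\nu_0}$, $|\nabla^3\Psi|\le Cs^3$, and
\[
\nabla^2\Psi=\int_0^se^{-rH}He^{-rH}dr+O(s^2\rho)=\tfrac12\big(I-e^{-2sH}\big)+O(s^2\rho).
\]
Lemma~\ref{lem:pos} gives $\tr(e^{-2sH}\Sigma)\le C/s$ there.
Thus $\Psi(x_{k+1})-\Psi(x_k)$ equals
\[
-\eta_kV(x_k)+\tfrac14\eta_k^2\tr\Sigma(x_k)+O(\eta\nu_1+\eta^2/s)
\]
plus a martingale increment whose conditional $L^r$ norms are $O(\eta s\sqrt{\nu_0})$.
Sum over the $O(\eta^{-2})$ steps of the run and apply Lemma~\ref{lem:mart}.
\end{proof}

\section{The limiting dynamics}\label{sec:limit}

The \emph{path} of a run $[m,n]$ is the function that equals $x_k$ on $[t_k-t_m,t_{k+1}-t_m)$ for $m\le k<n$, and equals $x_n$ afterwards.
The following lemma is deterministic.

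\begin{lemma}\label{lem:limit}
Consider a sequence of values $\eta\to0$ and, for each of them, a relaxed run all of whose subruns satisfy Proposition~\ref{prop:slow}\textnormal{(a)}.
Suppose the durations converge to $T'\le T$.
Then a subsequence of the paths converges uniformly to a curve $X$ that solves \eqref{eq:ode} on $[0,T']$.
\end{lemma}

\begin{proof}
Define step functions $v^\eta$, $b^\eta$, $\hat y^\eta$ from \eqref{eq:v} in the same way as the path, with $v^\eta=0$ after the end of the run.
The functions $v^\eta$ are bounded in $L^2(0,T)$.
Pass to a subsequence along which they converge weakly and the starting points converge.
The paths then converge uniformly to an absolutely continuous curve $X$, and $\dot X$ is the weak limit of $v^\eta$.
The curve lies in $Z$ because $V(x_k)\le2\nu_0$.

For each stratum $S$, the set $\{t\colon X_t\in S\}$ has at most countably many isolated points.
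At any other point of this set where $X$ is differentiable, $\dot X_t$ is tangent to $S$.
Hence $\dot X=P_X\dot X$ almost everywhere, and $P_Xv^\eta\to\dot X$ weakly in $L^2$.

Fix $T''<T'$.
On $[0,T'']$, the force $b^\eta-v^\eta$ is bounded in $L^2$, and its value at $t$ is a multiple of $\nabla V(\hat y^\eta_t)$, where $\hat y_t^\eta\to X_t$.
By \eqref{eq:thom},
\[
|P_{X_t}(b_t^\eta-v_t^\eta)|\le\epsilon^\eta_t\,|b_t^\eta-v_t^\eta|,
\]
where $0\le\epsilon^\eta_t\le1$ and $\epsilon_t^\eta\to0$ for each $t$.
By the Cauchy--Schwarz inequality and dominated convergence, $P_X(b^\eta-v^\eta)\to0$ in $L^1(0,T'')$.
By Proposition~\ref{prop:Pi}(e), $P_Xb^\eta\to P_Xb(X)$ boundedly and pointwise.
Thus $\dot X=P_Xb(X)$ almost everywhere on $[0,T']$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $K$ so that it contains the unit neighborhoods of the flow line from $x_0$ and of all the solutions mentioned in the hypothesis.
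Use the window $0\le k\le T/\eta^2$, and let $G_\eta$ be the intersection of the overwhelming probability events of Section~\ref{sec:energy}.
It suffices to take any sequence $\eta\to0$ and any outcomes in $G_\eta$, and to find a subsequence and an $X\in\mathcal X$ along which the maximum in the theorem tends to zero.

Let $[0,n]$ be the maximal run in the window.
By \eqref{eq:crudeX} and Gronwall's inequality, $|x_k-\Phi_{k\eta}(x_0)|\to0$ uniformly for $k\eta$ in any bounded interval.
So there are indices $m\le n$ with $m\eta\to\infty$ and $m\eta^2\to0$ such that this convergence is uniform over $k\le m$.
In particular $x_m\to\bar x$, and $\Phi_{k\eta}(x_0)\to\bar x$ uniformly over $k\ge m$.
Proposition~\ref{prop:relax} provides $m'$ with $m'\eta^2\to0$ and $\max_{m\le k\le m'}|x_k-\bar x|\to0$.
Steps have size $o(1)$ and $\bar x$ is interior to $K$, so $m'<n$ and $[m',n]$ is relaxed.

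By Lemma~\ref{lem:limit}, a subsequence of the paths of $[m',n]$ converges uniformly to a solution $X$ on some $[0,T']$ with $X_0=\bar x$.
This solution stays at distance at least $1$ from the boundary of $K$.
Hence the run eventually covers the whole window, $T'=T$, and $X\in\mathcal X$.
\end{proof}

\section{Large-sample asymptotics}\label{sec:large}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Fix an integer $L\ge4$ with $\eta_*^2\log(L/2)>3$, and let $T=2+\eta_*^2$.
Apply Section~\ref{sec:energy} to the windows $[N,LN]$ with $\eta=\eta_N$, and to each ball $K$ centered at the origin with sufficiently large integer radius.
Since $\gamma\le1/2$, we have $N\ge c\eta^{-2}$ and $|\eta_{k+1}-\eta_k|\le C\eta^3$ on the window.
By the Borel--Cantelli lemma, almost surely the conclusions hold for each $K$ and all large $N$.

Fix such an outcome in $\Omega_0$, and a ball $K$ containing the trajectory.
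For large $N$ we have $V(x_N)\le\nu_*$ and $\tau_{2N}-\tau_N\ge c/\eta$.
By Proposition~\ref{prop:relax}, $[2N,LN]$ is then a relaxed run, and its duration exceeds $3$.
Lemma~\ref{lem:limit} thus shows that any sequence of starting indices tending to infinity has a subsequence along which the paths on $[0,1]$ converge uniformly to a solution of \eqref{eq:gf}.

(i): By Sard's theorem on each stratum, the values of $R$ at critical points form a null set.
If $R(x_k)$ does not converge, choose
\[
\liminf R(x_k)<r<r'<\limsup R(x_k)
\]
with $r$ outside this set.
There are $m_j<n_j$, tending to infinity, such that $R(x_{m_j})<r$, $R(x_k)\ge r$ for $m_j<k\le n_j$, and $R(x_{n_j})>r'$.
Pass to a subsequence along which the paths started at $m_j$ converge to a solution $X$.
Then $R(X_0)=r$, and $R(X)\le r$ by \eqref{eq:dissipation}.
This forces $t_{n_j}-t_{m_j}>1$ eventually, so $R(X)\ge r$ as well.
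By \eqref{eq:dissipation}, $X$ is constant.
Hence $X_0$ is critical, which contradicts the choice of $r$.
Thus $R(x_k)$ converges.
Every accumulation point is now the starting point of a solution along which $R$ is constant, and is therefore critical.

(ii): Let $\gamma=1/2$, and view $[2^j,2^{j+1}]$ as part of the window with $N=2^{j-1}$.
Its duration tends to $\eta_*^2\log2$.
Put
\[
e_j=R(x_{2^j})-R_\infty,\qquad D_j=\sum_{2^j\le k<2^{j+1}}\eta_k^2|v_k|^2.
\]
Any positive power of $\eta$ decays geometrically in $j$.
So for a suitable $\varrho\in(0,1)$ and all large $j$, Proposition~\ref{prop:slow} gives
\begin{equation}\label{eq:blocks}
e_{j+1}\le e_j-cD_j+\varrho^j,\qquad\max_{2^j\le k\le2^{j+1}}|x_k-x_{2^j}|\le C\sqrt{D_j}+\varrho^j.
\end{equation}
Choose $k$ in this block with $|v_k|^2\le CD_j$, and recall that $v_k=-\nabla R(x_k)-\nabla V(\hat y_k)/\eta_k$.
Apply Lemma~\ref{lem:KL} at $\hat y_k$, and Proposition~\ref{prop:slow}(b) on $[k,2^{j+1}]$.
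After increasing $\varrho$, this gives
\[
|R(\hat y_k)-R_\infty|^\theta\le C\sqrt{D_j}+\varrho^j,\qquad e_{j+1}\le R(\hat y_k)-R_\infty+\varrho^j
\]
for some $\theta\in[1/2,1)$.
Define $F_j=e_j+2\sum_{i\ge j}\varrho^i$ and $G_j=cD_j+\varrho^j$.
Then $F_j-F_{j+1}\ge G_j$, so $F_j$ decreases to zero, and the last display gives $F_{j+1}^\theta\le C\sqrt{G_j}$.
By concavity,
\[
F_j^{1-\theta}-F_{j+1}^{1-\theta}\ge(1-\theta)F_j^{-\theta}G_j\ge c'\,G_j/\sqrt{G_{j-1}}.
\]
The right-hand side is therefore summable.
Since $2\sqrt{G_j}\le\sqrt{G_{j-1}}+G_j/\sqrt{G_{j-1}}$, so is $\sqrt{G_j}$.
By \eqref{eq:blocks}, $(x_k)$ is a Cauchy sequence.

(iii): Partition the large indices into consecutive runs with durations in $[1,2]$.
On each of them, Proposition~\ref{prop:slow}(c) shows that all partial sums of $\eta_k(V(x_k)-\frac14\eta_k\tr\Sigma(x_k))$ are $O(\eta^a)$.
Summation by parts against the monotone sequence $1/\eta_k$ gives, over that run,
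\[
\sum\big(V(x_k)-\tfrac14\eta_k\tr\Sigma(x_k)\big)=O(\eta^{a-1}),\qquad\text{whereas}\qquad\sum\eta_k\ge\eta^{-1}.
\]
Since $\dist(x_k,Z)\to0$, condition \eqref{F} and part (i) imply $\frac14\tr\Sigma(x_k)\to R_\infty$.
This proves the claim for $V$.
By \ref{A3}, the martingale $\sum_{k<n}\mathbf 1_{\{x_k\in K\}}(\ell(x_k,z_{k+1})-V(x_k))$ has predictable quadratic variation at most $C\sum_{k<n}V(x_k)=O(\sum_{k<n}\eta_k)$.
The strong law for martingales shows that it is $o(\sum_{k<n}\eta_k)$, which proves the claim for $\ell$.
\end{proof}

\section{Examples}\label{sec:examples}

Condition \eqref{eq:thom} can be checked one stratum at a time.
By Appendix~\ref{app:suban}\ref{B3}, any smooth subanalytic submanifold of $Z$ along which it holds is a stratum of some Thom stratification.

\begin{example}[An overparameterized network]\label{ex:tanh}
Let the input $\xi$ be uniform on $[-1,1]$, and let the label be $\tanh\xi$ plus standard Gaussian noise.
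Fit $h_x(\xi)=\sum_{j=1}^rc_j\tanh(w_j\xi)$, with $r\ge2$ and $x=(c,w)$, by half the squared error.
Then $V=\frac12\|h_x-\tanh\|^2$, with the $L^2$ norm of the input law, and \ref{A1}--\ref{A3} and \eqref{F} hold with $\sigma=1$.
Let
\[
S=\Big\{w_1=\cdots=w_r=1,\ \sum_jc_j=1,\ c_j>0\text{ for all }j\Big\}.
\]
The functions $\phi_i=\partial_w^i\tanh(w\xi)|_{w=1}$, $i=0,1,2$, are linearly independent.
With $\delta_j=w_j-1$, a second-order expansion near a point of $S$ therefore gives
\[
V\asymp\Big(\sum_jc_j-1\Big)^2+\Big(\sum_jc_j\delta_j\Big)^2+|\delta|^4.
\]
So $S$ is open in $Z$, and $H$ has rank $2$ on $S$ while $S$ has codimension $r+1$.
The nondegenerate theory applies at no point of $S$.

For a vector $e=(\dot c,0)$ tangent to $S$ we have $\partial_eh_x=c_1^{-1}(\sum_j\dot c_j\delta_j)\,\partial_{w_1}h_x+O(|\delta|^2)$.
Hence $|\partial_eV|\le C|\delta||\nabla V|+CV$, and \eqref{eq:thom} holds by \eqref{eq:loj}.
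On $S$ one finds $4R=r\|\phi_0\|^2+\|\phi_1\|^2\sum_jc_j^2$.
For $\bar x\in S$, the limit in Theorem~\ref{thm:main} is therefore unique for all time and is given by
\[
\dot c_j=-\tfrac12\|\phi_1\|^2\big(c_j-1/r\big).
\]
SGD spreads the weight evenly over the redundant neurons.
\end{example}

\begin{example}[Crossing the most singular stratum]\label{ex:through}
For $x=(\theta,\xi,v,w)\in\R\times\R\times\R^2\times\R^2$ let
\[
2V=\big(1+(\theta-1)^2\big)\xi^2+\theta^2|v|^2|w|^2+|v|^4+|w|^6.
\]
This is a sum of squares of polynomials, so it is the Kullback--Leibler divergence of a model \eqref{eq:gauss}, up to the factor $2$.
The zero set is the $\theta$-axis.

We compute the singularity types.
The variable $\xi$ contributes a factor $\varepsilon^{1/2}$ to the volume of $\{V\le\varepsilon\}$.
In the variables $p=|v|^2$ and $q=|w|^2$, Lebesgue measure is a multiple of $dp\,dq$.
Up to constants, the remaining constraints are $p\le\varepsilon^{1/2}$, $q\le\varepsilon^{1/3}$ and $\theta^2pq\le\varepsilon$.
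Near $\theta\ne0$ they define a set with volume of order $\varepsilon\log(1/\varepsilon)$.
Near $\theta=0$ the order is
\[
\int_0^{\varepsilon^{1/3}}\!\!\int_0^{\varepsilon^{1/2}}\min\Big\{1,\sqrt{\varepsilon/(pq)}\Big\}\,dp\,dq\asymp\varepsilon^{11/12}.
\]
So the origin has type $(17/12,1)$, and all other points of $Z$ have type $(3/2,2)$.

On the other hand, $|\nabla V|\ge c(|\xi|+|v|^3+|w|^5)$ and $|\partial_\theta V|\le C(\xi^2+|v|^2|w|^2)$.
Thus $|\partial_\theta V|\le C|\nabla V|^{16/15}$ near each point of $Z$, and the whole axis is a single Thom stratum.
On it $4R=1+(\theta-1)^2$, so the limit is unique and solves
\[
\dot\theta=-\tfrac12(\theta-1).
\]
Started at $\theta<0$, the limit crosses the origin at speed $1/2$.
Started at the origin, it leaves at once.
In Theorem~\ref{thm:large} the only critical point is $\theta=1$, so the iterates converge to it on $\Omega_0$.
\end{example}

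\begin{example}[Branching]\label{ex:branch}
Take \eqref{eq:gauss} with $F(v,w,\xi)=(vw,e^{-v-w}\xi)$ on $\R^3$.
The strata are the origin and the four halves of the $v$- and $w$-axes.
Started at the origin, SGD keeps $v_k=w_k$, so its limit is constant.
Started at $(\varepsilon,0,0)$ with $\varepsilon>0$, its limit solves $\dot v=\frac12(e^{-2v}-v)$.
If $\varepsilon\to0$ slowly enough as $\eta\to0$, the limit leaves the origin at speed $1/2$.
Any description of the limits that is closed under uniform convergence must therefore allow several solutions from one point.
\end{example}

\appendix

\section{A martingale inequality}

We use the conventions of Section~\ref{sec:energy}.

\begin{lemma}\label{lem:mart}
Let $M_k$ be $\mathcal F_{k+1}$-measurable random vectors indexed by the window.
Suppose that $\E_kM_k=0$ and $\E_k|M_k|^r\le C_r\mu^r$ for all $r\ge2$, where $\mu>0$ is deterministic.
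Then w.o.p., for all $i\le j$,
\[
\Big|\sum_{k=i}^{j-1}M_k\Big|\le\eta^{-a/2}\Big(\mu+\Big(\sum_{k=i}^{j-1}\E_k|M_k|^2\Big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
Fix $i$ and an integer $l\ge0$.
Stop the sum started at $i$ just before its predictable quadratic variation exceeds $4^l\mu^2$.
By \citet[Theorem~21.1]{Bur73}, the $r$th moment of the maximum of a martingale is at most a constant times the sum of the $(r/2)$th moment of its predictable quadratic variation and the $r$th moment of its largest increment.
Here this bound is $C_r'(2^l\mu)^r\eta^{-N_0}$.
Since $r$ is arbitrary, Markov's inequality shows that the maximum is w.o.p.\ at most $\frac12\eta^{-a/2}2^l\mu$.
Take a union bound over $i$ and the $O(\log1/\eta)$ relevant values of $l$.
For each $j$, use the smallest $l$ for which the sum has not been stopped before $j$.
\end{proof}

\section{Stratifications and {\L}ojasiewicz inequalities}\label{app:suban}

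We refer to \citet{BM88} for subanalytic sets and functions, and use the following results.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} Each point of $Z$ has a neighborhood on which $|\nabla V|\ge cV^\theta$ for some $c>0$ and $\theta<1$.
See \citet[Section~6]{BM88}.

\item\label{B2} If $\varphi,\psi$ are continuous subanalytic functions on a compact subanalytic set and $\varphi^{-1}(0)\subset\psi^{-1}(0)$, then $|\psi|\le C|\varphi|^\delta$ for some $C,\delta>0$.
See \citet[Theorem~6.4]{BM88}.

\item\label{B3} Given finitely many subanalytic sets, including $Z$, there is a compatible locally finite partition of $\R^d$ into smooth subanalytic submanifolds, on each of which $V$ has constant rank, that satisfies Thom's condition: if $y_j\in S'$ converges to $x\in S$, every limit of the spaces $\ker d(V|_{S'})(y_j)$ contains $\ker d(V|_S)(x)$.
See \citet{KP94} and \citet{Loi98}.
The former spaces are orthogonal to $\nabla V(y_j)$, and the latter is $T_xS$ when $S\subset Z$, so \eqref{eq:thom} holds.

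\item\label{B4} If $S$ is a bounded smooth subanalytic submanifold, $\varphi$ is real-analytic on $\R^d$, and $r\in\R$, there are $\theta<1$ and $C$ such that $|\varphi(x)-r|^\theta\le C|\nabla(\varphi|_S)(x)|$ for all $x\in S$ with $|\varphi(x)-r|$ sufficiently small.
This is the subanalytic case of \citet[Theorem~11]{BDLS07}, where the desingularizing function can be taken to be a power.
\end{enumerate}

The proof of Theorem~\ref{thm:large}(ii) uses the following consequence.
Its constants do not depend on the multiplier $\beta$.

\begin{lemma}\label{lem:KL}
For each $r\in\R$ there are $\theta\in[1/2,1)$ and $C,\delta>0$ such that
\[
|R(y)-r|^\theta\le C\big(|\nabla R(y)+\beta\nabla V(y)|+V(y)^\delta\big)
\]
for all $\beta\in\R$ and all $y\in K_1$ with $V(y)\le\delta$ and $|R(y)-r|\le\delta$.
\end{lemma}

\begin{proof}
Put $n=\beta\nabla V(y)$.
We may assume $|\nabla R(y)+n|\le1$, so that $|n|\le M$ for a fixed $M$.
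Let $G$ be the closure of
\[
\{(y',n')\colon y'\in K_1,\ |n'|\le M,\ n'\in\R\nabla V(y')\}.
\]
This is a compact subanalytic set containing $(y,n)$.
Apply \ref{B2} on $G$ to $V$ and the distance to $G\cap(Z\times\R^d)$.
We obtain $(x,n')\in G$ with $x\in Z$ and $|x-y|+|n'-n|\le CV(y)^{\delta'}$ for some $\delta'>0$.
Since $n'$ is a limit of multiples of gradients at points tending to $x$, condition \eqref{eq:thom} gives $P_xn'=0$.
Hence
\[
|P_x\nabla R(x)|\le|\nabla R(x)+n'|\le|\nabla R(y)+n|+CV(y)^{\delta'}.
\]
Only finitely many strata meet $K_2$.
Applying \ref{B4} to their intersections with the interior of $K_2$ gives $|R(x)-r|^\theta\le C|P_x\nabla R(x)|$ if $\delta$ is small, and we may take $\theta\ge1/2$.
Since $|R(y)-R(x)|\le CV(y)^{\delta'}$, the claim follows for any sufficiently small $\delta\le\theta\delta'$.
\end{proof}

\end{document}
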